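\documentclass{amsart}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}

\numberwithin{equation}{section}

\usepackage{amsmath,amssymb}

\newcommand{\Fq}{{\mathbb F}_q}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Aff}{{\mathbb A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\ff}{{\bf f}}
\newcommand{\hh}{{\bf h}}
\newcommand{\Prob}{\operatorname{Prob}}

\begin{document}

\title{The Hasse-Witt matrix of a random plane curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a power of an odd prime $p$. We show that the Hasse-Witt matrix is singular for at most a proportion $C/q$ of the ternary forms of degree $d$ over $\Fq$, where $C$ depends on $p$ but not on $d$. Hence, over any fixed and sufficiently large finite field of characteristic $p$, a positive proportion of the smooth plane curves of large degree are ordinary. Our lower bound for this proportion agrees to first order in $1/q$ with the value given by the model of Cais, Ellenberg, and Zureick-Brown.
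\end{abstract}
\maketitle

\section{Introduction}

Adolphson and Sperber \cite{AS2} extended Dwork's unit root formula \cite{Dw} from the Legendre family to projective hypersurfaces. Their formula, like Dwork's, requires the Hasse-Witt matrix to be invertible. This condition holds generically (Koblitz \cite{Ko}, Miller \cite{Mi}; see also \cite{AS1}), so it holds for most hypersurfaces of a given degree over a field that is large compared with the degree. Generic invertibility gives no such information when the field is fixed and the degree grows. In this paper we treat that regime for plane curves in odd characteristic.

Let $p$ be an odd prime, let $k=\bar{\mathbb F}_p$, and let $S=k[x_0,x_1,x_2]=\bigoplus_t S_t$. Define a $k$-linear operator $\psi$ on $S$ by
\[ \psi(x^u)=\begin{cases} x^v & \text{if $u=pv+(p-1,p-1,p-1)$,}\\ 0&\text{if $u$ is not of this form.}\end{cases} \]
For $f\in S_d$, $d\geq 3$, put
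\begin{equation}
H_f:S_{d-3}\to S_{d-3},\qquad H_f(g)=\psi(f^{p-1}g).
\end{equation}
In the monomial basis this is, up to sign, the Hasse-Witt matrix of \cite{AS2}. Its size is $M=\binom{d-1}{2}$. Suppose that $f$ has coefficients in $\Fq$, and let $X_f\subseteq\PP^2$ be the curve $f=0$. The numerator of the zeta function of $X_f$ has at most $M$ unit roots, and it has $M$ exactly when $H_f$ is invertible \cite[Proposition 1.3]{AS2}. If $X_f$ is smooth, then $M$ is its genus, $H_f$ represents the Cartier operator \cite{SV}, and $H_f$ is invertible if and only if $X_f$ is ordinary.

The determinant of $H_f$ is a nonzero polynomial of degree $(p-1)M$ in the coefficients of $f$. So if $f$ is chosen uniformly at random in $S_d(\Fq)$, then
\begin{equation}\label{trivial}
\Prob(\det H_f=0)\leq (p-1)M/q.
\end{equation}
For fixed $q$ this is vacuous once $d$ is large. Cais, Ellenberg, and Zureick-Brown \cite{CEZ} introduced a model of random $p$-divisible groups in which the limiting probability of being ordinary is
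\begin{equation}\label{model}
\prod_{i=1}^\infty(1+q^{-i})^{-1}=1-q^{-1}+O(q^{-3}).
\end{equation}
They asked which families of curves follow this model, and their data for plane curves over ${\mathbb F}_3$ agree with it. The answer depends on the family. Sankar \cite{San} showed that in odd characteristic the proportion of ordinary Artin-Schreier curves tends to $0$. Garton, Thunder, and Weir \cite{GTW} found the exact distribution for the curves $y^2=F(x)$, $F$ cubefree, in characteristic $3$, and it differs from the model. In that family the Hasse-Witt matrix is linear in $F$. As far as we know, no positive lower bound for the limiting proportion of ordinary plane curves has been available for any odd $q$.

Our main result removes the dependence on $d$ from \eqref{trivial}.

\begin{theorem}\label{main}
Let $p$ be an odd prime. There are constants $C$ and $d_0$, depending only on $p$, such that for every power $q$ of $p$ and for $f$ uniformly distributed in $S_d(\Fq)$ the following hold.

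{\rm (a)} For all $d\geq 3$, $\Prob(\det H_f=0)\leq C/q$.

{\rm (b)} For all $d\geq d_0$, $\Prob(\text{$X_f$ is smooth and not ordinary})\leq q^{-1}+Cq^{-2}$.
\end{theorem}

By Poonen \cite{Po}, the probability that $X_f$ is smooth tends to $\prod_{i=1}^3(1-q^{-i})$ as $d\to\infty$. This gives the following corollary, to be compared with \eqref{model}.

\begin{corollary}
There is a constant $C$ depending only on $p$ such that
\[ \liminf_{d\to\infty}\frac{\#\{f\in S_d(\Fq)\mid \text{$X_f$ is smooth and ordinary}\}}{\#\{f\in S_d(\Fq)\mid\text{$X_f$ is smooth}\}}\geq 1-\frac1q-\frac{C}{q^2}. \]
In particular, the left-hand side is positive for all but finitely many powers $q$ of $p$.
\end{corollary}

{\bf Remark 1.} We do not prove that the limit exists or that it equals \eqref{model}. The argument gives nothing for small $q$, and Section 4 uses both that $p$ is odd and that the ambient space is a plane.

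{\bf Remark 2.} Here is an outline of the proof. We count on affine subspaces of the form $\{f_0-u(x^p)f_1\}$, where $u$ has degree $m\approx\delta d$ for a small constant $\delta$. On such a subspace, $\det H_f$ is the determinant of a matrix that is linear in $u$. An estimate of Hooley-Katz type (Section 2) counts its zeros, provided that a certain singular locus has codimension proportional to $d^2$. The point is that this can be checked on the hyperplane at infinity (Section 6). There the problem is concentrated on an infinitesimal neighborhood of the curve $u=0$, and it can be solved by a local computation at the points where that curve is tangent to the level curves of $f_0/f_1$ (Sections 4 and 5).

The device of varying a polynomial by $p$-th powers goes back to Poonen \cite{Po}, and it is central in the work of Sawin and Shusterman \cite{SS}. Obtaining results for a large fixed $q$ from exponential bounds on Betti numbers follows Ellenberg, Venkatesh, and Westerland \cite{EVW}. Doing so by way of a singular locus follows Sawin \cite{Saw}.

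\section{Point counts}

In this section we record the two estimates that convert dimension bounds into probabilities. Varieties are over $k$. Throughout the paper, $C$ and the constants implied by $O(\cdot)$ depend only on $p$, and $C$ may change from line to line.

\begin{lemma}\label{bezout}
Let $Y$ be an open subset of a closed set $Y'\subseteq\Aff^\nu$, and let $\Delta$ be the sum of the degrees of the irreducible components of $Y'$. Let $\pi:\Aff^\nu\to\Aff^N$ be linear. If $\pi(Y)$ has codimension at least $c$, then it contains at most $\Delta q^{N-c}$ points of $\Fq^N$. If $Y'$ is defined by polynomials of degree at most $D$, then $\Delta\leq D^\nu$.
\end{lemma}

\begin{proof}
The closure of $Y$ is a union of components of $Y'$, and linear maps do not increase degree. An irreducible affine variety of dimension $r$ and degree $\Delta'$ has at most $\Delta'q^r$ points with coordinates in $\Fq$, whether or not it is defined over $\Fq$ \cite{LR}. The last assertion is the B\'ezout inequality \cite{He}.
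\end{proof}

The next lemma is a variant, for a product of projective spaces, of the estimate of Hooley and Katz \cite{Ho}.

\begin{lemma}\label{HK}
Let $L$ be an $(N\times N)$-matrix of linear forms on $\PP^n$ over $\Fq$, and put
\[ X=\{(w,r)\in\PP^n\times\PP^{N-1}\mid L(w)r=0\}. \]
Let $\Sigma\subseteq X$ be the set of points where the differentials of these $N$ equations are linearly dependent. If $\dim\Sigma\leq s$ with $0\leq s<n-1$, then
\[ \#X(\Fq)\leq q^{n-1}(1-q^{-1})^{-2}+C^{n+N}q^{(n+s)/2}. \]
\end{lemma}

\begin{proof}
The hypothesis implies that $X$ is a local complete intersection of pure dimension $n-1$. Its complement is a union of $N$ affine open sets. By Artin vanishing, $H^i(X,{\mathbb Q}_\ell)=H^i(\PP^n\times\PP^{N-1},{\mathbb Q}_\ell)$ for $i<n-1$.

The complex ${\mathcal K}={\mathbb Q}_\ell[n-1]$ on $X$ is perverse \cite[III.6]{KW}. The natural map from ${\mathcal K}$ to $({\mathbb D}{\mathcal K})(1-n)$ is an isomorphism off $\Sigma$. Its kernel and cokernel are therefore perverse sheaves on $\Sigma$, and their cohomology lies in degrees $[-s,s]$. Hence $H^i(X)\cong H^{2n-2-i}(X)^\vee(1-n)$ for $i>n+s$. These degrees contribute at most $\sum_{j\geq0}(j+1)q^{n-1-j}$ to the trace formula. In the other degrees the eigenvalues of Frobenius have absolute value at most $q^{(n+s)/2}$, by Deligne \cite{De}.

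It remains to bound the Betti numbers. Decompose $\PP^n\times\PP^{N-1}$ into $(n+1)N$ affine spaces. If $E_1,\dots,E_N$ are the equations of $X$ in one of them, the compactly supported cohomology of that piece of $X$ is, up to shift and twist, that of the Artin-Schreier sheaf of $\sum y_iE_i$. This is a polynomial of degree at most $3$ in at most $n+2N$ variables. By Katz \cite[Theorem 12]{Ka}, the sum of the Betti numbers of such a sheaf is at most exponential in the number of variables.
\end{proof}

\section{Pencils and the Cartier operator}

We use two small constants $\epsilon,\delta>0$ that depend only on $p$. Put
\[ m=\lfloor\delta d\rfloor,\qquad e=2d-pm,\qquad \kappa=(p-1)/2. \]
The constant $\epsilon\leq1/40$ is fixed in the proof of Proposition \ref{small}. The dimension estimates of Sections 4 and 5 have implied constants independent of $\delta$, and $\delta$ is taken small with respect to these constants. In particular, the finitely many degrees of size $O(m)$ that occur are less than $d/(10p)$. We assume until Section 7 that $d\geq d_0$ and $q\geq q_0$, where $d_0$ and $q_0$ are large in terms of $p$, $\epsilon$, and $\delta$.

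An element $\ff=(f_0,f_1)$ of $\B=S_d\times S_{d-pm}$ will be called a {\it pencil}. A set of pencils is {\it negligible} if it contains a proportion $O(q^{-2})$ of $\B(\Fq)$.

For $b\in S$ write $b^\sigma=b(x_0^p,x_1^p,x_2^p)$, so that $\psi(b^\sigma g)=b\psi(g)$. Define graded $S$-modules $F$ and $Q$ by
\[ F_j=S_{d-3+pj},\qquad Q_j=\bigoplus_{i=0}^{p-1}S_{d-3+j-im}, \]
where $b\in S$ acts on $F$ as multiplication by $b^\sigma$. Both modules are free. A pencil defines a homomorphism of graded modules
\begin{equation}
\Theta=\Theta_\ff:F\to Q,\qquad \Theta g=\big(\psi(f_0^{p-1-i}f_1^ig)\big)_{i=0}^{p-1}.
\end{equation}
Since $\binom{p-1}{i}\equiv(-1)^i\pmod p$, we have for $u\in S_m$ and $g\in F_0$
\begin{equation}\label{slice}
H_{f_0-u^\sigma f_1}(g)=\sum_{i=0}^{p-1}u^i(\Theta g)_i.
\end{equation}
For a pair of polynomials $\hh=(h_0,h_1)$, let $\dot\Theta_\hh$ be the derivative of $\Theta_\ff$ with respect to $\ff$ in the direction $\hh$. It satisfies $\dot\Theta_{b^\sigma\hh}=b\dot\Theta_\hh$.

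Let $v$ be a nonzero form of degree $\alpha\leq m$. We denote by $K_j(v)$ the kernel of
\[ \Theta:(F/vF)_j\to(Q/vQ)_j \]
and by $K^*_j(v)$ the dual of its cokernel. Thus $K_j^*(v)$ consists of the linear forms $\zeta$ on $Q_j$ that vanish on $vQ$ and on $\Theta F$. For a form $b$ we write $b\zeta$ for $r\mapsto\zeta(br)$, which lies in $K^*_{j-\deg b}(v)$. Counting dimensions gives, for $|j|\leq d/(10p)$,
\begin{equation}\label{index}
\dim K_j(v)-\dim K_j^*(v)=p(p-1)\alpha\Big(j+\frac{m-\alpha}{2}\Big).
\end{equation}

We call $\ff$ {\it nondegenerate} if $\Theta$ induces a surjection of sheaves on $\PP^2$. This is an open condition on $\B$.

\begin{lemma}\label{torsionfree}
Let $\ff$ be nondegenerate. Let $v$ and $b$ be relatively prime forms of degree at most $d/(10p)$, and let $|j|\leq d/(10p)$. If $\zeta\in K^*_j(v)$ is nonzero, then $b\zeta\neq0$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the finite scheme $v=b=0$. The space $F_j$ is a direct sum of spaces $S_t$ with $t\geq j+d/p-3$. For such $t$, which exceed $\deg v+\deg b$, the map $S_t\to H^0(\Gamma,{\mathcal O}(t))$ is surjective. By nondegeneracy, $F_j$ maps onto the sections over $\Gamma$ of the sheaf attached to $Q(j)$. The ideal $(v,b)$ is saturated, so $F_j$ maps onto $(Q/(v,b)Q)_j$. Thus $b\zeta=0$ implies $\zeta=0$.
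\end{proof}

For $P\in\PP^2(k)$ let $P'$ be the point whose coordinates are the $p$-th powers of those of $P$. In affine coordinates $x,y$, the value $\psi(G)(P')$ is the coefficient of $(x-x(P))^{p-1}(y-y(P))^{p-1}$ in the Taylor expansion of $G$ at $P$. So $(G,g)\mapsto\psi(Gg)(P')$ is a perfect pairing on ${\mathcal O}_P/{\mathfrak m}_P^{[p]}$, where ${\mathfrak m}_P^{[p]}$ is generated by the $p$-th powers of the elements of ${\mathfrak m}_P$. It follows that $\Theta$ is surjective at $P'$ if and only if the $p$ products $f_0^{p-1-i}f_1^i$ are linearly independent modulo ${\mathfrak m}_P^{[p]}$. In particular, replacing $f_0$ by $f_0-u^\sigma f_1$ does not affect nondegeneracy.

\begin{lemma}\label{degenerate}
Let $\ff$ be uniformly distributed in $\B(\Fq)$.

{\rm (a)} The probability that $\ff$ is degenerate is $O(q^{-1})$.

{\rm (b)} If $E\subseteq S_d(\Fq)$ consists of forms defining smooth curves, then
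\[ \Prob(\text{$f_0\in E$ and $\ff$ is degenerate})\leq Cq^{-1}\Prob(f_0\in E)+Cq^{-2}. \]
\end{lemma}

\begin{proof}
Suppose that $f_1(P)\neq0$ and put $\phi=f_0/f_1$. The products are independent at $P$ if and only if $(\phi-\phi(P))^{p-1}\notin{\mathfrak m}_P^{[p]}$. This holds unless $P$ is a critical point of $\phi$ with degenerate Hessian. The same applies with $f_0$ and $f_1$ exchanged. If both vanish at $P$, the products are independent when $df_0$ and $df_1$ are independent at $P$. So failure at $P$ is a condition of codimension at least $3$ on the classes of $f_0,f_1$ modulo ${\mathfrak m}_P^{[p]}$.

We now use the method of \cite{Po}. In a standard affine chart write
\[ f_i=\sum_{0\leq r,s<p}x^ry^sg_{irs}^\sigma. \]
The $2p^2$ polynomials $g_{irs}$ are independent. Each is uniform among the polynomials of degree at most some bound, and these bounds lie between $t=\lfloor d/(2p)\rfloor$ and $d$. Failure at $P$ means that $(P',(g_{irs}(P')))$ lies in a closed set $Y\subseteq\Aff^2\times\Aff^{2p^2}$. This set does not depend on $d$, and its fibers over $\Aff^2$ have codimension at least $3$.

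If $P$ has degree $j\leq t$ over $\Fq$, the values $g_{irs}(P')$ are uniform in ${\mathbb F}_{q^j}$. So failure at some point of degree $j$ has probability $O(q^{2j}q^{-3j})$.

To treat the points of degree greater than $t$, cut $Y$ successively by the $2p^2$ hypersurfaces $z_{irs}=g_{irs}(x,y)$. At each stage there are $O(d^{2p^2})$ components, and we discard those lying over a single point of degree at most $t$. The image in $\Aff^2$ of any other component contains a point of degree greater than $t$. The values at that point of the polynomials of degree at most $t$ span an $\Fq$-space of dimension at least $t$. So the next hypersurface contains the component with probability at most $q^{-t}$. If this never happens, nothing is left at the end, because $\dim Y<2p^2$. These points therefore contribute $O(d^{2p^2}q^{-t})$. This proves (a), and it shows that the points not rational over $\Fq$ contribute $O(q^{-2})$.

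For (b), fix $f_0\in E$ and let $P\in\PP^2(\Fq)$. Failure at $P$ has probability $O(q^{-3})$ if $f_0(P)\neq0$, and $O(q^{-2})$ if $f_0(P)=0$. So it suffices to show that $\max(0,\#X_{f_0}(\Fq)-2q)$ has bounded mean over $S_d(\Fq)$. This holds because $\#X_{f_0}(\Fq)$ has mean $q+O(1)$ and variance $O(q)$.
\end{proof}

\section{Local computations on a curve}

In this section $v$ is a fixed irreducible form of degree $\alpha\leq m$. Let $a$ be the irreducible form with $a^p=v^\sigma$. Let $Z$ be the curve $a=0$ and $\tilde Z$ its normalization. After permuting the coordinates, we may assume that $Z$ meets the affine plane $x_0=1$, with coordinates $x,y$, and that $a_y=\partial a/\partial y$ is nonzero. We identify $S_t$ with the polynomials in $x,y$ of degree at most $t$, and we write $A_t=(S/aS)_t=H^0(Z,{\mathcal O}(t))$.

Three standard facts will be used repeatedly. Let $D$ be an effective divisor on $\tilde Z$.
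\begin{itemize}
\item One has $\dim A_t\geq\alpha t-\alpha^2$.
\item The elements of $A_t$ that vanish on $D$ form a space of dimension at most $\max(0,\alpha t-\deg D+1)$.
\item If $t\geq d/2$ and $\deg D\leq\alpha d/4$, then the image of $A_t$ in $H^0(D,{\mathcal O}(t))$ has codimension at most $\alpha^2$.
\end{itemize}
The last one holds because $H^0(\tilde Z,{\mathcal O}(t))$ maps onto $H^0(D,{\mathcal O}(t))$ and contains $A_t$ with codimension at most $\alpha^2$.

Put $\phi=f_0/f_1$. The degrees of $f_0$ and $f_1$ are congruent mod $p$, so
\[ \tau=f_1\,df_0-f_0\,df_1 \]
is a section of $\Omega^1_{\tilde Z}(e)$. At an affine point $P$ of $Z$ with $a_y(P)f_1(P)\neq0$, the functions $\xi=x-x(P)$ and $a$ are local coordinates on the plane. Give them weights $1$ and $2$, respectively. Let $T$ be the set of such points at which
\begin{equation}\label{tangency}
\phi=\phi(P)+\beta\xi^2+\beta'a+(\text{terms of weight}>2),\qquad \beta\beta'\neq0.
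\end{equation}
The points of $T$ are simple zeros of $\tau$, so $|T|\leq\alpha e+\alpha^2$. The set $T$ depends only on $\ff$ modulo $a^2$.

Fix a real number $\theta$ with $60\alpha^2\leq\theta\leq\alpha d/4$.

\begin{lemma}\label{Tlarge}
Outside a subset of $\B$ of codimension at least $\theta/15$, the section $\tau$ is nonzero and its zeros outside $T$ have total multiplicity at most $\theta$.
\end{lemma}

\begin{proof}
At most $\alpha^2$ points of $\tilde Z$ lie at infinity or over a zero of $a_y$. So if the conclusion fails, one of the following holds.

(1) The section $\tau$ vanishes on an effective divisor $D=\sum n_PP$ with $\theta/3\leq\deg D\leq\theta/3+2$, where $f_1(P)=0$ whenever $n_P=1$.

(2) The section $\tau$ has at least $\theta/3$ simple affine zeros with $a_yf_1\neq0$ and $\beta'=0$.

In case (1), fix $D$. The conditions involve only the restrictions of $f_0,f_1$ to $2D$. We claim that at $P$ they have codimension at least $1+n_P/3$. If $n_P=1$, the codimension is $2$. Let $n_P\geq2$, and let $j$ be the smaller of the orders of $f_0$ and $f_1$ at $P$. The case $2j\geq n_P$ has codimension at least $n_P$. If $n'=n_P-2j>0$, the derivative of $\phi$ or of $1/\phi$ must vanish to order $n'$, and the codimension is $2j+n'-\lfloor n'/p\rfloor$. As $p\geq3$, this is at least $\max(2,2n_P/3)$, which proves the claim. Now let the points of $D$ vary. The pencils satisfying (1) have codimension at least $\theta/9-2\alpha^2\geq\theta/15$.

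In case (2), replace $f_0$ by $f_0+ah$. This leaves $\tau$ unchanged and adds $h(P)/f_1(P)$ to $\beta'$. So the codimension is at least $\theta/3-\alpha^2$.
\end{proof}

In the next two lemmas we assume that $\ff$ satisfies the conclusion of Lemma \ref{Tlarge}. Then $|T|\geq\alpha e-\theta-2>\alpha d$, so no nonzero element of $A_d$ vanishes on $T$.

For a pair $\hh$ put $\chi=f_1h_0-f_0h_1$. For $0\leq j\leq d/4$, let ${\mathcal X}_j\subseteq k^T$ be the space of restrictions $\chi|_T$ with $\deg h_0\leq d-j$ and $\deg h_1\leq d-pm-j$. The divisor of common zeros of $f_0$ and $f_1$ on $\tilde Z$ has degree at most $\theta$. So the pairs in $A_{d-j}\times A_{d-pm-j}$ with $\chi=0$ form a space of dimension at most $\theta+1$. The elements of $A_{e-j}$ that vanish on $T$ form a space of dimension at most $\theta+3$. Hence
\begin{equation}\label{chi}
\dim{\mathcal X}_j\geq\alpha(e-2j)-O(\theta).
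\end{equation}

For $P\in T$, $0\leq l\leq\kappa$, and a polynomial $g$, put
\[ c_{P,l}(g)=\psi\big((f_0-\phi(P)f_1)^{p-1-l}f_1^lg\big)(P'). \]
We can write $c_{P,l}(g)=\varepsilon_{P,l}(\Theta g)$, where $\varepsilon_{P,l}(r)$ is a linear combination of the values at $P'$ of the $p$ components of $r\in Q$. These combinations depend only on $\phi(P)$, and for fixed $P$ they are linearly independent. They vanish on $vQ$ because $v(P')=0$.

\begin{lemma}\label{local}
There are nonzero constants $\gamma_{P,l}$ $(l\leq\kappa)$ and $\gamma'_{P,l}$ $(l<\kappa)$, depending only on $\ff$ modulo $a^2$, with the following properties for every polynomial $G$.

{\rm (a)} One has $c_{P,l}(a^{\kappa+l}G)=\gamma_{P,l}G(P)$. In particular, $c_{P,l}$ vanishes on the multiples of $a^{\kappa+l+1}$.

{\rm (b)} Let $l<\kappa$ and $\nu\geq2$, and replace $\ff$ by $\ff+a^\nu\hh$. If $\nu+i>\kappa+l+1$, then $c_{P,l}(a^iG)$ does not change. If $\nu+i=\kappa+l+1$, it changes by $\gamma'_{P,l}\chi(P)G(P)$.
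\end{lemma}

\begin{proof}
The map $G\mapsto\psi(G)(P')$ is a linear form on $k[\xi,a]/(\xi^p,a^p)$ that does not vanish on the socle. So it consists of multiplying by a fixed unit and then taking the coefficient of $\xi^{2\kappa}a^{2\kappa}$, a monomial of weight $6\kappa$. We apply this to $f_1^{p-1}(\phi-\phi(P))^{2\kappa-l}g$.

For $g=a^{\kappa+l}G$ all terms have weight at least $6\kappa$. By \eqref{tangency}, the result is a nonzero multiple of
\[ \binom{2\kappa-l}{\kappa}\beta^\kappa\beta'^{\kappa-l}G(P). \]
The binomial coefficient is prime to $p$, which gives (a).

In (b), $\phi$ changes by $a^\nu\chi(P)/f_1(P)^2$ plus terms of weight greater than $2\nu$. Since $\nu\geq2$, the product $f_1^{p-1}(\phi-\phi(P))^{2\kappa-l}a^iG$ changes by
\[ (2\kappa-l)f_1(P)^{p-3}\chi(P)G(P)\,(\beta\xi^2+\beta'a)^{2\kappa-l-1}a^{\nu+i} \]
plus terms of higher weight. The displayed expression has weight $6\kappa+2(\nu+i-\kappa-l-1)$. Both $2\kappa-l$ and $\binom{2\kappa-l-1}{\kappa}$ are prime to $p$, which gives (b).
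\end{proof}

Let $t\leq d$ and $0\leq i\leq\kappa$. Consider the polynomials $g$ of degree at most $t$ that are divisible by $a^i$ and satisfy
\[ c_{P,l}(g)=0\qquad\text{for all $P\in T$ and $0\leq l<\kappa-i$.} \]
Let $N_i(t)$ be the space of their classes modulo $a^{2\kappa-i}$. By Lemma \ref{local}(a), the conditions depend only on the class. Note that $N_\kappa(t)=0$. For $i<\kappa$ and $g\in N_i(t)$, let $\bar g\in A_t$ be the restriction of $g/a^i$ to $Z$.

If $\bar g=0$, then $g$ defines an element of $N_{i+1}(t)$. If that element is zero, then $g=a^{2\kappa-i-1}G$, and the conditions with $l=\kappa-i-1$ show that $G$ vanishes on $T$, hence on $Z$. Therefore
\begin{equation}\label{filtration}
\dim\{g\in N_i(t)\mid\bar g=0\}\leq\dim N_{i+1}(t).
\end{equation}

\begin{lemma}\label{perturb}
Let $i<\kappa$, let $\nu=2(\kappa-i)$, and let ${\mathcal G}\subseteq A_t\setminus\{0\}$ be constructible. On the affine space of pencils $\ff+a^\nu\hh$, the spaces $N_{i'}(t)$ with $i'>i$ are constant. The pencils in this affine space for which some $g\in N_i(t)$ has $\bar g\in{\mathcal G}$ have codimension at least
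\[ \alpha(e-t)-\dim{\mathcal G}-\dim N_{i+1}(t)-O(\theta). \]
\end{lemma}

\begin{proof}
The first assertion follows from Lemma \ref{local}(b). By the same lemma, the conditions on $g$ with $l<\kappa-i-1$ do not depend on $\hh$, and they involve only the class of $g$ modulo $a^{2\kappa-i-1}$. If $\bar g\in{\mathcal G}$, this class therefore lies in a set that is independent of $\hh$ and has dimension at most $\dim{\mathcal G}+\dim N_{i+1}(t)$.

Fix such a class and a representative $g_0$, and write $g=g_0+a^{2\kappa-i-1}G$ with $G\in A_t$. The remaining conditions are those with $l=\kappa-i-1$. They read
\[ c_{P,l}(g_0)+\gamma_{P,l}G(P)+\gamma'_{P,l}\chi(P)\bar g(P)=0\qquad(P\in T), \]
where $c_{P,l}$ is computed for $\ff$. Let $T_0$ be the set of zeros of $\bar g$ in $T$. Then $|T_0|\leq\alpha t$ because $\bar g\neq0$. The equations for $P\in T_0$ confine $G$ to an affine space of dimension at most $\alpha t-|T_0|+1$. The other equations determine $\chi$ on $T\setminus T_0$ in terms of $G$. So $\chi|_T$ lies in a set of dimension at most $\alpha t+1$.

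Letting the class vary, we find that $\chi|_T$ lies in a set of dimension at most $\dim{\mathcal G}+\dim N_{i+1}(t)+\alpha t+1$. The linear map $\hh\mapsto\chi|_T$ has image ${\mathcal X}_{\nu\alpha}$, which has dimension at least $\alpha e-O(\theta)$ by \eqref{chi}.
\end{proof}

Put $t_0=\lfloor e/2\rfloor$.

\begin{corollary}\label{generic}
There is a constant $C_0$, depending only on $p$, with the following property. Outside a subset of $\B$ of codimension at least $\theta/15$, the conclusion of Lemma \ref{Tlarge} holds and $\dim N_i(t_0)\leq C_0\theta$ for all $i$.
\end{corollary}

\begin{proof}
We use descending induction on $i$. Suppose that $\dim N_{i+1}(t_0)\leq C\theta$, and let $c$ be a positive integer. Let ${\mathcal G}\cup\{0\}$ be a subspace of codimension $c$ in $A_{t_0}$. (If there is none, \eqref{filtration} already gives $\dim N_i(t_0)\leq C\theta+c$.) If $\dim N_i(t_0)>C\theta+c$, then by \eqref{filtration} some $\bar g$ lies in ${\mathcal G}$. Since $\dim{\mathcal G}\leq\alpha t_0+1-c$ and $e\geq2t_0$, Lemma \ref{perturb} shows that this happens in codimension at least $c-C\theta-O(\theta)$ on each affine space $\ff+a^\nu\hh$. A suitable $c=O(\theta)$ makes this at least $\theta$.
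\end{proof}

\section{Kernels and cokernels along a curve}

We apply Section 4 twice. For a curve of large degree, we show that a kernel vector and a cokernel vector always pair nontrivially with some deformation of the pencil. For a curve of small degree, we show that certain kernels and cokernels vanish. In both propositions, $v$ ranges over forms with coefficients in $k$.

\begin{proposition}\label{large}
Outside a negligible set, every nondegenerate pencil has the following property. Let $v$ be irreducible with $m/2\leq\deg v\leq m$, let $0\leq j\leq2m$, and let $g\in K_0(v)$ and $\zeta\in K^*_{-j}(v)$ be nonzero. Then
\[ \zeta(\dot\Theta_\hh g)\neq0\quad\text{for some $\hh\in S_{d-pj}\times S_{d-pm-pj}$.} \]
\end{proposition}

\begin{proof}
We shall show that for fixed $v$ the nondegenerate pencils without this property have codimension at least $4m^2$. This suffices. Indeed, when $v$ varies, the codimension is still at least $2m^2$. For given $\deg v$ and $j$, consider the offending tuples $(\ff,v,g,\Theta g/v,\zeta)$ with $g\in F_0$. They form an open subset of a set defined by equations of degree at most $p+1$ in $O(d^2)$ variables. By Lemma \ref{bezout}, the proportion of exceptions is at most $C^{d^2}q^{-2m^2}$, which is $O(q^{-2})$ for $q\geq q_0$.

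So fix $v$ and use the notation of Section 4 with $\theta=60m^2$. We may restrict to pencils that satisfy the conclusion of Corollary \ref{generic}. As $d-t_0=O(m)$, we then have
\begin{equation}\label{bounds}
|T|=\alpha e+O(m^2),\qquad\dim N_i(d)=O(m^2)\quad\text{for all $i$.}
\end{equation}
Suppose that $\zeta(\dot\Theta_\hh g)=0$ for all $\hh$. We proceed in four steps.

{\it Step 1: a multiple of $\zeta$ is supported on $T$.} Let $F'\subseteq F/vF$ be the submodule of classes of forms divisible by $a^{p-1}$. We claim that $\Theta:F'\to Q/vQ$ is injective. Since $\tau\neq0$, the powers $1,\phi,\dots,\phi^{p-1}$ form a basis of $k(Z)$ over $k(Z)^p$. So if $v$ divides $\Theta(a^{p-1}G)$, it divides $\psi(a^{p-1}GG')$ for every polynomial $G'$. Then $v^\sigma=a^p$ divides $a^{p-1}G$, as claimed.

Let ${\mathcal C}$ be the cokernel. Comparing the Hilbert functions of $F'$ and $Q/vQ$ gives
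\[ \dim{\mathcal C}_{j'}=\kappa(\alpha e+\alpha^2-3\alpha)\qquad\text{for all $j'\geq-d/(10p)$.} \]
Both $F'$ and $Q/vQ$ have depth $2$, so a general linear form is a nonzerodivisor on ${\mathcal C}$. It therefore acts bijectively in this range of degrees. By Lemma \ref{local}(a), the $\varepsilon_{P,l}$ with $P\in T$ and $l<\kappa$ are linear forms on ${\mathcal C}_{j'}$. They are independent for large $j'$, hence throughout the range. By \eqref{bounds}, their span has codimension $O(m^2)$ in ${\mathcal C}_{j'}^*$.

By Lemma \ref{torsionfree}, the subspace $S_{j_0-j}\zeta$ of ${\mathcal C}^*_{-j_0}$ has dimension at least $\alpha(j_0-j-\alpha)$. So for a suitable fixed $j_0=O(m)$ there is $w\in S_{j_0-j}$ with
\begin{equation}\label{support}
0\neq w\zeta=\sum_{P\in T}\sum_{l'<\kappa}\zeta_{P,l'}\,\varepsilon_{P,l'}.
\end{equation}
Let $l$ be the largest index for which some $\zeta_{P,l}$ is nonzero. Define $\mu\in k^T\setminus\{0\}$ by $\mu_P=\zeta_{P,l}\gamma_{P,l}$.

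{\it Step 2: the leading term of $g$.} Represent $g$ by a polynomial, and let $a^i$ be the exact power of $a$ that divides it. Then $i\leq p-1$, and $c_{P,l'}(g)=0$ for all $P$ and $l'$. If $i\geq\kappa$, Lemma \ref{local}(a) with index $i-\kappa$ shows that $g/a^i$ vanishes on $T$, which is impossible. So $i<\kappa$, and $g$ defines an element of $N_i(d)$ with $\bar g\neq0$.

{\it Step 3: two orthogonality relations.} Put $j_1=pj_0+p\alpha$ and $t_1=d-3-j_1$. The form $w\zeta$ vanishes on $\Theta(a^{\kappa+l}G)$ whenever $\deg G\leq t_1$. By \eqref{support} and Lemma \ref{local}(a),
\begin{equation}\label{orth1}
\sum_{P\in T}\mu_PG(P)=0\qquad\text{for all $G\in A_{t_1}$.}
\end{equation}
Next put $\nu=\kappa+l+1-i$, so that $2\leq\nu\leq p-1$. Our hypothesis, applied to $w^\sigma a^\nu\hh$, gives $(w\zeta)(\dot\Theta_{a^\nu\hh}g)=0$. By \eqref{support} and Lemma \ref{local}(b),
\[ \sum_{P\in T}\zeta_{P,l}\gamma'_{P,l}\chi(P)\bar g(P)=0\qquad\text{for all $\chi\in{\mathcal X}_{j_1}$.} \]
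By \eqref{chi}, the space ${\mathcal X}_{j_1}$ has codimension $O(m^2)$ in $k^T$. Hence
\begin{equation}\label{orth2}
\big(\mu_P\bar g(P)\big)_{P\in T}\in W_l,
\end{equation}
where $W_l\subseteq k^T$ is a subspace of dimension $O(m^2)$ that depends only on $l$ and on $\ff$ modulo $a^2$.

{\it Step 4: there are few possibilities for $\bar g$.} Let ${\mathcal G}$ be the set of all nonzero $\bar g\in A_d$ for which \eqref{orth1} and \eqref{orth2} hold with some $l<\kappa$ and some $\mu\neq0$. This set depends only on $\ff$ modulo $a^2$. We claim that $\dim{\mathcal G}=O(m^2)$.

Let $\omega_Z$ be the dualizing sheaf of $Z$. By Serre duality, \eqref{orth1} says that $\mu$ is the vector of residues of a section $\omega\neq0$ of $\omega_Z(-t_1)\otimes{\mathcal O}_Z(T)$. Then $\bar g\omega$ is a nonzero section of $\omega_Z(d-t_1)\otimes{\mathcal O}_Z(T)$ whose vector of residues lies in $W_l$. The sections with this property form a space of dimension at most
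\[ \dim W_l+h^0\big(\omega_Z(d-t_1)\big)=O(m^2). \]
On $\tilde Z$, the divisor of zeros of $\bar g$ is contained in that of $\bar g\omega$. So each such section arises from only finitely many $\bar g$, up to scalars. This proves the claim.

We now apply Lemma \ref{perturb} with $t=d$, for each $i<\kappa$. The set ${\mathcal G}$ is constant on the affine spaces of that lemma. By \eqref{bounds}, the pencils under consideration have codimension at least $\alpha(d-pm)-O(m^2)$. This exceeds $4m^2$ because $\alpha\geq m/2$ and $\delta$ is small.
\end{proof}

\begin{proposition}\label{small}
If $\epsilon$ is small enough, then outside a negligible set every nondegenerate pencil has the following property. For all irreducible $v$ of degree at most $\epsilon m$,
\[ K_{-\lceil3m/4\rceil}(v)=0\qquad\text{and}\qquad K^*_{-\lfloor m/4\rfloor}(v)=0. \]
\end{proposition}

\begin{proof}
Fix $v$ of degree $\alpha\leq\epsilon m$, and suppose that one of the two spaces is nonzero. Put $j=-\lceil m/2\rceil$. In the first case, multiply a nonzero element by all forms of the appropriate degree. Since $F/vF$ is free over $S/vS$, this gives $\dim K_j(v)\geq\alpha m/5$. In the second case, Lemma \ref{torsionfree} gives $\dim K_j^*(v)\geq\alpha m/5$ in the same way. By \eqref{index}, in both cases
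\[ \dim K_j(v)\geq\alpha m/5-O(\alpha^2)\geq\alpha m/10, \]
provided that $\epsilon$ is small.

Choose $\eta\in(0,1)$ with $C_0\eta<1/10$, and require $\epsilon\leq\eta/60$. Apply Corollary \ref{generic} with $\theta=\eta\alpha m$. If $\ff$ satisfied its conclusion, then $K_j(v)$ would inject into $N_0(t_0)$, by Lemma \ref{local}(a) with $l=\kappa$. This would give $\dim K_j(v)<\alpha m/10$. So $\ff$ lies in a set of codimension at least $\eta\alpha m/15$. The curves of degree $\alpha$ depend on $A\leq2\alpha^2$ parameters. Hence the nondegenerate pencils that fail for some $v$ of degree $\alpha$ have codimension at least $\eta\alpha m/30$.

To count them, we need the bound $\Delta\leq C^{\alpha d}$ in Lemma \ref{bezout}. Up to a nonzero constant, $\psi$ has the same description in any linear coordinates, provided the coordinates on its target are twisted by Frobenius. There are $A+1$ points that lie on no curve of degree $\alpha$. So, using one of $A+1$ coordinate systems, we may assume that $v$ is monic of degree $\alpha$ in $x_2$. Write
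\begin{equation}\label{division}
f_i=\bar f_i+v^\sigma h_i\qquad(i=0,1),
\end{equation}
where $\bar f_i$ has degree less than $p\alpha$ in $x_2$. Every class in $F/vF$ has a unique representative $g$ with the same bound, and the components of $\Theta_{\bar\ff}g$ then satisfy this bound too. The forms with this bound, in any one of the degrees involved, make up a space of dimension $O(\alpha d)$. So the condition $\Theta_{\bar\ff}g=vr$ defines a closed set $Y_0$ by equations of degree at most $p$ in the $O(\alpha d)$ coefficients of $v,\bar\ff,g,r$. The same is true of the condition on a cokernel vector $\zeta$, if we use as unknowns the values of $\zeta$ on the monomials with this bound.

Adjoin the variables $\hh,\ff$ and the equations \eqref{division}. This gives a closed set $Y'$ in $\nu=O(d^2)$ variables, isomorphic to the product of $Y_0$ with an affine space. The conditions that $v$ be irreducible, that $\ff$ be nondegenerate, and that $g$ (or $\zeta$) be nonzero are open. The set $Y_0$ has at most $C^{\alpha d}$ components. Each has codimension $c=O(\alpha d)$, and it is a component of the zero set of $c$ general linear combinations of the equations of $Y_0$. The equations \eqref{division}, and any linear equations, have degree at most $p$ in the $A$ coefficients of $v$ and degree at most $1$ in the other variables. By the bihomogeneous B\'ezout bound for isolated solutions \cite{MS}, the corresponding component of $Y'$ has degree at most
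\[ p^{c+A}\binom{\nu}{A}\leq C^{\alpha d}(Cd/\alpha)^{4\alpha^2}\leq C^{\alpha d}. \]
Lemma \ref{bezout} now bounds the proportion of exceptions by $\sum_{\alpha\geq1}(C^dq^{-\eta m/30})^\alpha$, which is $O(q^{-2})$.
\end{proof}

\section{The hyperplane at infinity}

We now choose the subspaces on which to count. Put $n=\lfloor\epsilon m^2/8\rfloor$. Since $\epsilon\leq1/40$ and $m$ is large, $\dim S_{\lfloor\epsilon m\rfloor}\leq n/4$.

\begin{lemma}
There is a subspace $U'\subseteq S_m$ of dimension $2n$, defined over $\Fq$, such that every nonzero $u\in U'$ has an irreducible factor of degree at least $(1-\epsilon)m$.
\end{lemma}

\begin{proof}
A form with no such factor is a product of two forms of degrees $m_1,m_2\geq\epsilon m$. For given $m_1$ these products have codimension $m_1m_2\geq\epsilon m^2/2$ in $S_m$. Let $\Pi$ be the cone of all of them. Suppose that $V$ is defined over $\Fq$, has dimension less than $2n$, and meets $\Pi$ only in $0$. Then $\Pi+V$ has codimension at least $\epsilon m^2/4$. By Lemma \ref{bezout}, it contains at most a proportion $C^{m^2}q^{-\epsilon m^2/4}<1$ of $S_m(\Fq)$. We enlarge $V$ by a rational vector outside $\Pi+V$ and continue.
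\end{proof}

Fix such a space $U'$, and fix a subspace $U\subseteq U'$ of dimension $n$ defined over $\Fq$. For $u\in U'\setminus\{0\}$ we have $\dim K_0(u)=\dim K_0^*(u)$, by \eqref{index}. We say that $\ff$ is {\it regular at $u$} if, for all nonzero $g\in K_0(u)$ and $\zeta\in K_0^*(u)$, the space
\begin{equation}\label{radical}
\{b\in S_m\mid\text{$\zeta(b\,\dot\Theta_\hh g)=0$ for all $\hh\in S_{d-pm}\times S_{d-2pm}$}\}
\end{equation}
has dimension at most $n/4$. This depends only on $\ff$ modulo $u^\sigma$. It is an open condition on $\B\times\PP(U')$, since $[g]$ and $[\zeta]$ range over projective bundles. We call $\ff$ {\it regular} if it is regular at every $u\in U'\setminus\{0\}$. The regular pencils form an open subset of $\B$.

\begin{proposition}\label{regular}
Outside a negligible set, every nondegenerate pencil is regular.
\end{proposition}

\begin{proof}
Let $\ff$ have the properties in Propositions \ref{large} and \ref{small}. Write $u=vv_1$ with $v$ irreducible and $\deg v_1\leq\epsilon m$. Let $g\in K_0(u)$ and $\zeta\in K_0^*(u)$ be nonzero.

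We first show that $g\notin vF$. Otherwise, let $w$ be a divisor of $u$ of largest degree such that $v\mid w$ and $g=w^\sigma g'$ for some $g'$. Then $w\neq u$. For an irreducible factor $v'$ of $u/w$, the form $g'$ gives a nonzero element of $K_{-\deg w}(v')$. Multiplying it by a form prime to $v'$ gives a nonzero element of $K_{-\lceil3m/4\rceil}(v')$, contrary to Proposition \ref{small}.

Next we show that $v_1\zeta\neq0$. Otherwise there is a divisor $w$ of $v_1$ such that $w\zeta$ is nonzero and is killed by an irreducible factor $v'$ of $v_1$. By Lemma \ref{torsionfree}, multiplying $w\zeta$ by a form prime to $v'$ gives a nonzero element of $K^*_{-\lfloor m/4\rfloor}(v')$. This again contradicts Proposition \ref{small}.

Now let $b\in S_m$ be prime to $v$, and put $j=m+\deg v_1$. By Lemma \ref{torsionfree}, $bv_1\zeta$ is a nonzero element of $K^*_{-j}(v)$. Proposition \ref{large} provides $\hh$ with
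\[ 0\neq(bv_1\zeta)(\dot\Theta_\hh g)=\zeta(b\,\dot\Theta_{v_1^\sigma\hh}g). \]
So the space \eqref{radical} is contained in $vS_{\deg v_1}$, and its dimension is at most $n/4$.
\end{proof}

For $g\in K_0(u)$ and $\zeta\in K_0^*(u)$, the linear form $b\mapsto\zeta(b\cdot\Theta g/u)$ on $S_m$ does not depend on the representative of $g$. Let $\Sigma_\infty$ be the set of tuples $(\ff,[u],[g],[\zeta])$ such that $u\in U$, the pencil $\ff$ is regular at $u$, and this linear form vanishes on $U$.

\begin{lemma}\label{infinity}
{\rm (a)} Let $u\in U'\setminus\{0\}$ and $\rho\geq1$. The pencils that are regular at $u$ and have $\dim K_0(u)\geq\rho$ have codimension at least $2\rho-1$ in $\B$.

{\rm (b)} One has $\dim\Sigma_\infty\leq\dim\B+n/4$.
\end{lemma}

\begin{proof}
(a) It suffices to treat the locus where $\dim K_0(u)=\rho$. Its tangent space at $\ff$ is annihilated by the image of the bilinear map
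\[ K_0(u)\times K_0^*(u)\to\B^*,\qquad(g,\zeta)\mapsto\big(\hh\mapsto\zeta(\dot\Theta_\hh g)\big). \]
By regularity, this map is nonzero on every pair of nonzero vectors. By Hopf's lemma, its image spans a space of dimension at least $2\rho-1$. (The kernel of the induced map on the tensor product misses the Segre variety, which has dimension $2\rho-2$.)

(b) Omit the vanishing condition. By (a), the resulting set of tuples has dimension at most $\dim\B+(n-1)-(2\rho-1)+(2\rho-2)=\dim\B+n-2$. It is a union of affine spaces, obtained by replacing $\ff$ by $\ff+u^\sigma\hh$ while keeping $u,g,\zeta$ fixed. This replacement adds $\dot\Theta_\hh g$ to $\Theta g/u$, modulo $u$. So it adds $\zeta(b\,\dot\Theta_\hh g)$ to the linear form. By regularity, the resulting linear map from the pairs $\hh$ to $U^*$ has rank at least $3n/4$. Hence the vanishing condition has codimension at least $3n/4$ on each of these affine spaces.
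\end{proof}

Let $\B^\circ$ be the open set of regular pencils for which $H_{f_1}$ is invertible and $\Theta$ is injective on $F_0$. Let $R\subseteq Q_{-m}$ be the subspace of elements whose last component is zero. The last component of $\Theta:F_{-m}\to Q_{-m}$ is $H_{f_1}$. So when $H_{f_1}$ is invertible, $\Theta$ is injective on $F_{-m}$ and
\begin{equation}\label{split}
Q_{-m}=R\oplus\Theta F_{-m}.
\end{equation}

\begin{lemma}\label{injective}
Outside a negligible set, every regular pencil with $H_{f_1}$ invertible lies in $\B^\circ$.
\end{lemma}

\begin{proof}
Suppose that $\Theta g=0$ with $g\in F_0\setminus\{0\}$. Since $\Theta$ is injective on $F_{-m}$, the form $g$ gives a nonzero element of $K_0(u)$ for every $u\in U\setminus\{0\}$. So the fiber of $\Sigma_\infty$ over $\ff$ has dimension at least $n-1$. By Lemma \ref{infinity}(b), such pencils have codimension at least $3n/4-1$. Now apply Lemma \ref{bezout} to the pairs $(\ff,g)$.
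\end{proof}

Define $z:R\to Q_0$ by $z(r_0,\dots,r_{p-2},0)=(0,r_0,\dots,r_{p-2})$. For $\ff\in\B^\circ$ and $(\lambda,u)\in k\oplus U'$, put
\[ L(\lambda,u):R\to Q_0/\Theta F_0,\qquad L(\lambda,u)r=\lambda zr-ur. \]
The source and the target have the same dimension. The map $z-u$ identifies $R$ with the kernel of the map $Q_0\to S_{d-3}$ given by $(r_i)\mapsto\sum u^ir_i$. So by \eqref{slice},
\begin{equation}\label{affine}
\ker L(1,u)\cong\ker H_{f_0-u^\sigma f_1}.
\end{equation}
At $\lambda=0$ we use \eqref{split}. It shows that the relation $ur=\Theta g$ identifies $\ker L(0,u)$ with $K_0(u)$, and that the dual of the cokernel of $L(0,u)$ is $K_0^*(u)$.

\begin{lemma}\label{corank}
Let ${\mathcal S}$ be an irreducible component of $\{f\in S_d\mid\dim\ker H_f\geq\rho\}$, where $\rho\geq1$. Suppose that ${\mathcal S}$ contains $f_0-u^\sigma f_1$ for some $\ff\in\B^\circ$ and $u\in U'$. Then ${\mathcal S}$ has codimension at least $\min(2\rho-1,2n)$.
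\end{lemma}

\begin{proof}
Suppose that ${\mathcal S}$ has codimension $c<2n$. Its inverse image in $\B^\circ\times U'$ is nonempty and irreducible of codimension $c$. The nonempty fibers of this inverse image over $\B^\circ$ have dimension at least $2n-c>0$. So its closure in $\B^\circ\times\PP(k\oplus U')$ meets the hyperplane $\lambda=0$, in a set of codimension $c$ in $\B^\circ\times\PP(U')$. On that set $\dim K_0(u)\geq\rho$, by \eqref{affine} and semicontinuity. Lemma \ref{infinity}(a) gives $c\geq2\rho-1$.
\end{proof}

\begin{proposition}\label{count}
Outside a negligible set, every nondegenerate $\ff\in\B(\Fq)$ with $H_{f_1}$ invertible satisfies
\[ q^{-n}\,\#\{u\in U(\Fq)\mid\det H_{f_0-u^\sigma f_1}=0\}\leq q^{-1}+O(q^{-2}). \]
\end{proposition}

\begin{proof}
By Proposition \ref{regular} and Lemma \ref{injective}, we may assume that $\ff\in\B^\circ$. Regard $L$ as a square matrix of linear forms on $\PP^n=\PP(k\oplus U)$. Let $\Sigma_\ff$ be the set defined in Lemma \ref{HK}. It consists of the points $([\lambda:u],[r])$ with $L(\lambda,u)r=0$ for which some linear form $\zeta\neq0$ on $Q_0/\Theta F_0$ satisfies
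\[ \zeta\circ L(\lambda,u)=0,\qquad\zeta(zr)=0,\qquad\zeta(br)=0\ \text{ for all $b\in U$.} \]
These sets are the fibers of a closed set $\Sigma\subseteq\B^\circ\times\PP^n\times\PP(R)$.

Let $W$ be an irreducible component of $\Sigma$. We claim that either $\dim W\leq\dim\B+n/2$, or the image of $W$ in $\B$ has codimension at least $n$.

Every point of $\Sigma$ with $\lambda=0$ comes from a point of $\Sigma_\infty$. So if $W$ meets $\lambda=0$, Lemma \ref{infinity}(b) gives $\dim W\leq\dim\B+n/4+1$. Suppose that $W$ does not meet $\lambda=0$, and let $W'$ be its image in $\B^\circ\times U$. The fibers of $W'$ over $\B^\circ$ are both projective and affine, hence finite, so $\dim W'\leq\dim\B$. Let $\rho$ be the dimension of $\ker L$ at a general point of $W'$. Then $\dim W\leq\dim W'+\rho-1$. By Lemma \ref{corank}, $W'$ has codimension at least $\min(2\rho-1,2n)$ in $\B\times U$. If $\rho>n$, the image of $W$ in $\B$ has codimension at least $n$. If $\rho\leq n$, then
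\[ \dim W\leq\dim\B+\min(\rho-1,n-\rho)\leq\dim\B+n/2. \]
This proves the claim.

Put $s=\lfloor3n/4\rfloor$, and intersect $\Sigma$ with $s$ general divisors of bidegree $(1,1)$ on $\PP^n\times\PP(R)$. By the claim, the image of the intersection in $\B$ has codimension at least $n/5$. This image contains every $\ff\in\B^\circ$ with $\dim\Sigma_\ff\geq s$. Take as variables $\ff,\lambda,u,r,\zeta$ and the form $g$ with $\lambda zr-ur=\Theta g$. Then Lemma \ref{bezout} applies with $D=p+1$ and $\nu=O(d^2)$, and it shows that this image is negligible.

For the remaining pencils, \eqref{affine} and Lemma \ref{HK} bound the left-hand side in the proposition by
\[ q^{-1}(1-q^{-1})^{-2}+C^{d^2}q^{-n/8}. \]
Since $n$ is at least a constant multiple of $d^2$, the last term is at most $q^{-2}$ for $q\geq q_0$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Both assertions are trivial for bounded $q$, so we may assume that $q$ is large in terms of $p$. Let $\pi_d$ be the probability that $\det H_f=0$ for $f\in S_d(\Fq)$.

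Suppose that $d\geq d_0$. Choose $f_0$, $f_1$, and $u\in U(\Fq)$ independently and uniformly, and put $f=f_0-u^\sigma f_1$. Then $f$, $f_1$, and $u$ are also independent and uniform. The pencil $(f,f_1)$ is degenerate if and only if $(f_0,f_1)$ is. Let $E\subseteq S_d(\Fq)$ be any set of forms whose Hasse-Witt matrices are singular. By Proposition \ref{count},
\begin{align}\label{final}
(1-\pi_{d-pm})\Prob(f\in E)&=\Prob(\text{$f\in E$ and $H_{f_1}$ is invertible})\\
&\leq\Prob(\text{$f\in E$ and $(f,f_1)$ is degenerate})+q^{-1}+O(q^{-2}).\nonumber
\end{align}

Take for $E$ the set of all forms with singular Hasse-Witt matrix. By Lemma \ref{degenerate}(a), there is a constant $C_1$ depending only on $p$ such that
\[ (1-\pi_{d-pm})\,\pi_d\leq C_1/q\qquad\text{for $d\geq d_0$.} \]
By \eqref{trivial}, we may enlarge $C_1$ so that $\pi_d\leq2C_1/q$ for $3\leq d<d_0$. Assume that $q\geq4C_1$. If $\pi_{d-pm}\leq2C_1/q$, then $1-\pi_{d-pm}\geq1/2$, so $\pi_d\leq2C_1/q$. Induction on $d$ proves (a).

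Now take for $E$ the set of forms that define smooth curves which are not ordinary. By (a), Lemma \ref{degenerate}(b), and \eqref{final},
\[ (1-Cq^{-1})\Prob(f\in E)\leq q^{-1}+O(q^{-2}). \]
This proves (b). \qed

\end{document}
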